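# The phase transition at α = 1 in the unregularized Hastings–Levitov model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Hastings–Levitov model HL(α) with slit particles and no regularization, as the particle size tends to zero. We prove a sharp transition at α = 1. For α ≤ 1 every particle is microscopic. For α > 1 the set of successive capacities converges to the range of a subordinator of index 1/α, and every limit cluster is random and almost surely not a disk. For small α we prove a uniform integral means estimate on the boundary. It implies that every limit has an absolutely continuous Loewner driving measure and is nearly round.

## 1. Introduction

Let Δ = {|z| > 1} and 𝕋 = ℝ/2πℤ. Let $f_t^\theta$ be the conformal map of Δ onto Δ minus a radial slit at $e^{i\theta}$, normalized by $f_t^\theta(z)\sim e^tz$ at infinity. Fix α > 0 and 0 < c ≤ 1, and let θ₁, θ₂, … be independent and uniform on 𝕋. The model HL(α) of Hastings and Levitov [HL] is
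$$\Phi_0(z)=z,\qquad \Phi_{n+1}=\Phi_n\circ f_{t_{n+1}}^{\theta_{n+1}},\qquad t_{n+1}=\tau\big(c\,|\Phi_n'(e^{i\theta_{n+1}})|^{-\alpha}\big).$$
Here τ is a fixed increasing homeomorphism of [0,∞) with
$$s-Cs^{3/2}\le\tau(s)\le s .$$
This covers the three conventions in use:

- τ(s) = log(1+s), the original "strike" model of [HL];
- τ(s) = s, which rescales the capacity, as in [NST, STV];
- τ(s) = log(1 + s/(1+2√s)), which rescales the slit length, as in [JST12].

Put $T_n=t_1+\dots+t_n$. Fix T > 0 and let
$$N_T=\min\{n:T_n\ge T\},\qquad \mathcal R_c=\{T_n:n\ge0\}\cap[0,T].$$
The growth is the Loewner chain driven by the measure $\nu_c$ on 𝕋×[0,T] that equals $\delta_{\theta_n}\otimes dt$ for $T_{n-1}\le t<T_n$. Driving measures form a weakly compact set, and the Loewner map at time T depends continuously on the measure [JST12, Proposition 1]. By a *limit* we mean a subsequential limit in law of $\nu_c$ as c → 0, together with its hull at time T.

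### Previous results

Hastings and Levitov predicted a sharp transition at α = 1, from round growth to random anisotropic growth. This is stated as an open problem in [JST15].

For α = 0 the particles are independent. The limit is then a disk [NT], or a deterministic Loewner hull if the angles are not uniform [JST12]. Finer results for α = 0 appear in [Sil, BGV, CLPZ].

For α > 0 the results I know of concern regularized models. Rohde and Zinsmeister [RZ] proved growth estimates for one such model. In the others, Φ′ is evaluated at $e^{\sigma+i\theta}$ with σ > 0.

- Johansson Viklund, Sola and Turner [JST15] obtain a disk for every α if σ ≫ (log 1/c)^{-1/2}.
- The strongest result is due to Norris, Silvestri and Turner [NST]. They obtain a disk for α < 1 if σ ≥ c^{1/2−η}, and for α = 1 if σ ≥ c^{1/5−η}, where η > 0 is arbitrary.
- Sola, Turner and Viklund [STV] obtain a single-slit limit in a different model, with constant capacities and biased angles.

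To my knowledge, no small-particle limit theorem was known for unregularized HL(α) with any α > 0, and no non-round limit was known for HL(α), regularized or not.

### New results

**Theorem 1 (the transition).** Let c → 0.

(a) If α < 1, there is κ > 0 with $\mathbb P(\max_{n\le N_T}t_n>c^\kappa)\to0$. If α = 1, then $\log(1/c)\max_{n\le N_T}t_n$ is tight. In both cases $\mathcal R_c\to[0,T]$ in probability.

(b) If α > 1, then $\mathcal R_c$ converges in law, in the Hausdorff metric, to $\mathcal R\cap[0,T]$. Here $\mathcal R$ is the closed range of the driftless subordinator with Lévy measure $\Pi(t,\infty)=\tau^{-1}(t)^{-1/\alpha}$.

For τ(s) = s this is the 1/α-stable subordinator. If also α = 2, then $\mathcal R$ is the zero set of Brownian motion.

**Theorem 2 (shape for α > 1).** Let α > 1. Every limit is almost surely of the form $\delta_{\theta(t)}\otimes dt$, with θ locally constant on an open set of full measure. Its hull at time T is almost surely not a disk, and is not deterministic. Moreover, for every η > 0,
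$$\mathbb P\big(N_T\le c^{-\max(1/\alpha,\,1/2)-\eta}\big)\to1 .$$

**Theorem 3 (shape for small α).** There are q > 0 and C < ∞, depending only on τ, such that for all α ≤ q/4, c ≤ 1 and n ≥ 1,
$$\frac1n\sum_{k<n}\mathbb E\int_{\mathbb T}|\Phi_k'(e^{i\theta})|^{-q}\,d\theta\le C. \tag{1}$$
For these α, both $cN_T$ and $1/(cN_T)$ are tight as c → 0. Every limit almost surely has a density ρ with respect to Λ = dθ dt/2π, and
$$\mathbb E\int(\rho-1)^2\,d\Lambda\le C_T\,\alpha .$$
In particular, as α → 0 the limit hulls tend in probability to the disk of radius $e^T$, in the Carathéodory sense.

**Scope.** Theorem 2 proves the supercritical half of the Hastings–Levitov prediction for the slit model. I do not prove exact roundness for 0 < α ≤ 1, or uniqueness of the law of the limiting angles for α > 1. The supercritical mechanism uses the tips of the slits, so it does not apply to rounded particles. In fact it separates slit HL(2) from diffusion-limited aggregation. HL(2) becomes macroscopic after at most $c^{-1/2-o(1)}$ particles, whereas Kesten's bound [Kes] for particles of diameter √c corresponds to at least order $c^{-3/4}$.

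**Method.** Since Φ′ vanishes at each tip, 1/|Φ′| has a tail of order 1/λ. The resulting non-integrability is noted in [STV], and anomalously large particles were seen numerically in [SL]. The difficulty is to compare the tips with the rest of a boundary about which little is known.

Section 4 shows that essentially all large particles land near undistorted tips, which gives an exact tail law. The tip weights that appear are analogues of the β-numbers of Carleson and Makarov [CM]. Section 5 shows that small particles create so many tips that, for α > 1, large particles arrive before the small ones contribute any capacity. Section 7 proves Theorem 3 with a Lyapunov function.

## 2. Conformal estimates

We use coordinates $z=e^{y+ix}$. Write ⟨F⟩ for the mean of F over 𝕋 and P[F](x,y) for its Poisson integral. For a finite composition Φ of slit maps, put
$$X(x,y)=|\Phi'(e^{y+ix})|^{-1},\qquad X(x)=X(x,0).$$
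The map Φ is algebraic. So Φ′ is analytic and nonzero on the circle, except at finitely many points where it has power behaviour. In particular, log X is the Poisson integral of its boundary values.

**Lemma 4.** Fix y₀ < ∞. With C depending only on y₀:

1. $X(x,y)\le(1-e^{-2y})^{-1}$.
2. $|\nabla\log X|\le6/(e^{2y}-1)$.
3. If y ≤ y′ ≤ y₀ and |x−x′| ≤ y′, then $yX(x,y)\le Cy'X(x',y')$.
4. If X ≥ λ on an arc J ⊂ 𝕋 of length H, then $X(x,y)\ge C^{-1}\lambda\min(1,H/y)$ for x ∈ J and y ≤ y₀.

*Proof.* Parts 1 and 2 are the classical inequalities of Loewner and Goluzin for univalent functions on Δ [Pom], together with Φ′(∞) ≥ 1.

For part 3, part 2 lets us assume x = x′. Let K be the cluster, R = Φ′(∞) its capacity, $z=e^{y+ix}$ and $z'=e^{y'+ix}$. Some a ∈ K has |Φ(z)−a| ≥ R, and also |Φ(z′)−a| ≤ CR. Koebe's distortion theorem along a radius, applied to the univalent function 1/(Φ(1/ζ)−a) on the unit disk, gives
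$$\frac{|\Phi'(z)|}{|\Phi(z)-a|^2}\ge\frac{y}{Cy'}\,\frac{|\Phi'(z')|}{|\Phi(z')-a|^2}.$$
Part 3 follows.

For part 4, take a subarc J′ ∋ x of length h = min(H,y,1), and let $z=e^{h+ix}$. The image of J′ has diameter at most h/λ and harmonic measure at least 1/C from Φ(z). The set K is connected, and dist(Φ(z),K) ≤ C diam K. So Beurling's estimate gives dist(Φ(z),K) ≤ Ch/λ. By Koebe's theorem X(x,h) ≥ λ/C. Now apply part 3. ∎

**One slit.** The map $f=f_t^0$ satisfies $(f+1)^2/f=e^t(z+1)^2/z$. Define β ∈ (0,π) by $\cos(\beta/2)=e^{-t/2}$. The arc |x| < β is mapped to the two sides of the slit, with
$$f(e^{ix})=e^{y(x)},\qquad \cosh(y(x)/2)=e^{t/2}\cos(x/2).\tag2$$
When the slit is added, an old boundary point x ∈ (0,2π) receives the new coordinate γ(x), where $\cos(\gamma/2)=e^{-t/2}\cos(x/2)$. Its value of X is multiplied by
$$\gamma'(x)=\big(1+b^2/\sin^2(x/2)\big)^{-1/2},\qquad b^2=e^t-1.\tag3$$
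We set γ′ = 0 at the attachment point. At distance r from that point,
$$\gamma'\le\min(1,r/b),\qquad 1-\gamma'\le\min(1,\pi^2b^2/r^2),\qquad|(\log\gamma')'|\le1/r.\tag4$$

The function $1+b^2/\sin^2(x/2)$ is a sum of log-convex functions, so it is log-convex. Hence $(\gamma')^{-1/2}$ is convex. Equivalently, γ has nonpositive Schwarzian derivative, and this property is preserved by composition. We obtain the minimum principle familiar from interval dynamics:

**(U)** On an interval where no particle has landed, the superlevel sets of the derivative of a composition of maps γ are intervals.

## 3. Following the boundary

In Sections 3–6, c is small. Constants may depend on α, T, τ and on the exponents p, η of Section 5. Let $(\mathcal F_n)$ be the natural filtration, and set
$$\varepsilon=c^{1/\alpha},\quad L=\log(1/\varepsilon),\quad n_*=\lfloor c^{-2}\rfloor,\quad N=N_T\wedge n_*,\quad B=4\alpha+1 .$$
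Thus $n_*^2\varepsilon^B\le\varepsilon$. We examine the cluster only at times n < N, when all its slits have $t_j<T$.

Call $\xi_n=\varepsilon/|\Phi_n'|$ the *level*. Particle k has level $\ell_k=\xi_{k-1}(\theta_k)$, and $t_k=\tau(\ell_k^\alpha)$. Since $T_{N-1}<T$,
$$G(\lambda):=\mathbb E\,\#\{k\le N:\ell_k>\lambda\}=\frac1{2\pi}\mathbb E\sum_{n<N}|\{\xi_n>\lambda\}|\le C\lambda^{-\alpha}\qquad(\lambda\le1).\tag5$$

Label a point of slit j by $x\in(-\beta_j,\beta_j)$ if its coordinate at time j is $\theta_j+x$. Let $p_j(x)$ be its level at time j, and let $D_{j,n}(x)$ be the x-derivative of its coordinate at time n. Then:

- $D_{j,n}\le1$, and $D_{j,n}$ decreases in n;
- the level of the point at time n is $p_j(x)D_{j,n}(x)$.

The *length at time n* of a set of labels is the integral of $D_{j,n}$ over it. This is 2π times the conditional probability that particle n+1 hits the set. Put $\delta_{j,n}=D_{j,n}(0)$. Let $y_j$ be the value of y(0) in (2), so that $y_j\asymp\beta_j\asymp\sqrt{t_j}$.

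**Lemma 5.** For j < N there is a number $w_j\asymp y_j\,\xi_{j-1}(\theta_j,y_j)\le C\varepsilon$ such that
$$p_j(x)\le Cw_j/|x|,\qquad p_j(x')\le Cp_j(x)\quad\text{for }|x|\le|x'|,$$
$$p_j(x)=\frac{w_j}{|x|}\exp O(x^2/\beta_j^2)\quad\text{for }|x|\le\beta_j/2 .$$

*Proof.* By (2), with y = y(x),
$$p_j(x)=\xi_{j-1}(\theta_j,y)\,e^{-y-t_j/2}\,\frac{\sinh(y/2)}{|\sin(x/2)|},\qquad \frac{\sinh^2(y/2)}{\sinh^2(y_j/2)}=1-\frac{\sin^2(x/2)}{\sin^2(\beta_j/2)}.$$
Define $w_j=\lim_{x\to0}|x|p_j(x)$ and apply parts 1–3 of Lemma 4. ∎

**Lemma 6.** Let n < N and μ ≥ ε⁴.

(a) If $\varepsilon/n_*\le y\le\infty$ and $\xi_n(x,y)\ge e\mu$, then $P[1_{\{\xi_n>\mu\}}](x,y)\ge1/(CL)$.

(b) $|\{x:\sup_y\xi_n(x,y)\ge e\mu\}|\le CL\,|\{\xi_n>\mu\}|+C\varepsilon/n_*$.

*Proof.* Lemma 5 gives $|\{\xi_n>\lambda\}|\le Cn_*\varepsilon/\lambda$ for all λ > 0. Hence $\int\log^+(\varepsilon^B\xi_n)\le C\varepsilon^2/n_*$. Also
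$$\log\frac{\xi_n(x,y)}\mu\le P\Big[(B+4)L\,1_{\{\xi_n>\mu\}}+\log^+(\varepsilon^B\xi_n)\Big](x,y).$$
In (a) the last term contributes O(ε). Part (b) is the weak (1,1) maximal inequality. ∎

At y = ∞ we have $\xi_n=\varepsilon e^{-T_n}$. So part (a) and (5) give
$$\mathbb EN\le CL\,G(\varepsilon/C)\le CL/c.\tag6$$
In particular $\mathbb P(N=N_T)\to1$.

### Cells and active sets

Let $\bar p_j(x)=\sup_{|x'|\ge|x|}p_j(x')$. Divide each side of slit j into the intervals $\{a/2<\bar p_j\le a\}$, $a\in2^{\mathbb Z}$. We call such an interval a *cell of height a*. On it,
$$a/C\le p_j\le a\le Cw_j/|x| .$$
The initial circle is one further cell, of height ε.

By Lemma 5, cells of height greater than $\varepsilon^{-B}$ receive in total at most $Cn_*^2\varepsilon^{1+B}\le C\varepsilon$ expected hits by time N. We discard these cells and include this error where needed.

Fix λ ∈ [ε⁴,1]. A point in a cell of height a is *active* at time n if $aD_{j,n}(x)>\lambda$. The following facts are immediate, the last one by (U).

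- Points of level greater than λ are active, and active points have level at least λ/C.
- Active sets decrease in time. At most CL cells of each slit are ever active.
- The active set of a cell begins with at most one component. In one step, a component that is not hit leaves at most one component, and a component that is hit leaves at most two.

### Clean slits

For a large constant C₁, define the *core* of slit j at time n by
$$U_{j,n}=\{|x|<\min(\beta_j,\;C_1w_j\delta_{j,n}/\lambda)\}.$$
It decreases in n. The slit is *clean* at time n if
$$\sum_{m=j}^{n-1}\ \operatorname*{osc}_{U_{j,m}}\ \log\frac{D_{j,m+1}}{D_{j,m}}\le\frac1L ,$$
where a hit on the core counts as infinite oscillation. The slit *breaks* when it first fails to be clean. On a clean core,
$$D_{j,n}=(1+O(1/L))\,\delta_{j,n}.\tag7$$

**Lemma 7.** All active points of a clean slit lie in its core. The expected number of slits that break by time N is at most CL²/λ.

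*Proof.* Suppose slit j is clean at time n and $x\notin U_{j,n}$. Let m ≥ j be the first time with $x\notin U_{j,m}$. Then $D_{j,m}(x)\le2\delta_{j,m}$ and $|x|\ge C_1w_j\delta_{j,m}/\lambda$. So $aD_{j,n}(x)\le C\lambda/C_1$, which is at most λ for large C₁.

Suppose a clean core has length H at time n. By (4), a particle landing at distance r from it causes oscillation at most H/r. The conditional expectation of min(1, L·oscillation) is therefore at most
$$CLH\log(8\pi/H)\le CL^2(H+\varepsilon^B).$$
For a slit that breaks, these minima sum to at least 1.

By (7), $H\le C\lambda^{-1}\delta_{j,n}\min(\beta_j,w_j\delta_{j,n})$. So the part $|x|<\frac12\min(\beta_j,w_j\delta_{j,n})$ of the core has length at least λH/C. By Lemma 5 its level exceeds 1/C. The total length of the clean cores at time n is thus at most $C\lambda^{-1}|\{\xi_n>1/C\}|$. Sum over n < N and use G(1/C) ≤ C. ∎

## 4. The tail law

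**Proposition 8.** Let α > 0 and $\lambda=\varepsilon^{1/((\alpha+2)(\alpha+4))}$. For n < N there are $\mathcal F_n$-measurable numbers $W_n\ge0$ and sets $E_n\subset\mathbb T$ such that, uniformly in μ ≥ λ,
$$\mathbb P(\ell_{n+1}>\mu,\ \theta_{n+1}\notin E_n\mid\mathcal F_n)=(1+O(1/L))\,\frac{W_n}\mu,\tag8$$
and
$$\mathbb P(\theta_{n+1}\in E_n\text{ for some }n<N)\le\lambda.\tag9$$

*Proof.* Call slit j *good* at time n if it is clean and $C_1w_j/\lambda\le\beta_j/L$. Otherwise call it *bad*. A bad slit stays bad. Let $E_n$ consist of the current coordinates of the active points of bad slits, and put
$$W_n=\frac1\pi\sum_{j\text{ good}}w_j\delta_{j,n}^2 .$$

On a good slit, all points of level greater than μ lie in the core. By Lemma 5 and (7), the level there is $(1+O(1/L))w_j\delta_{j,n}/|x|$. These points therefore have total length $(2+O(1/L))w_j\delta_{j,n}^2/\mu$. The initial circle has level at most ε < λ. This proves (8).

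*There are few bad slits.* A slit that is bad at birth has $\sup_y\xi_{j-1}(\theta_j,y)\ge\lambda/(CL)$. By Lemma 6(b) and (5), the expected number of these is at most $CL^{1+\alpha}\lambda^{-\alpha}$. Together with Lemma 7, this bounds the expected number of bad slits by $\lambda^{-1-\alpha}$.

*Bad slits are screened before they are hit.* At the stopping time when a slit becomes bad, each of its cells has at most two active components. Follow one of them until it is hit, or vanishes, or time N is reached. Let H be its length at a time n in this period.

Times with $H<\varepsilon/n_*$ contribute at most ε to the probability of a hit. Suppose $H\ge\varepsilon/n_*$, and let x be the current coordinate of a point of the component. Parts 1 and 4 of Lemma 4, at height H, give H ≤ Cε/λ. Put
$$Q=\lambda^{-\alpha-3},\qquad y=QH\le C\varepsilon\lambda^{-\alpha-4}\le1 .$$
Part 4 also gives $\xi_n(x,y)\ge e\mu$ with μ = λ/(CQ).

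The Poisson kernel is at most $Cy/(y^2+|x-\theta|^2)$. By Lemma 6(a), the part of $\{\xi_n>\mu\}$ within distance CLy of x therefore has measure at least y/(CL). By (4), a particle landing there multiplies $D_{j,n}$ on the whole component by at most
$$CLy\,\mu^{-\alpha/2}\le CL\,\varepsilon\,\lambda^{-(\alpha+4)(1+\alpha/2)}=CL\varepsilon^{1/2}\le\tfrac12 .$$

Such a halving has conditional probability at least QH/(CL), while a hit has conditional probability H/2π. After CL halvings the component has vanished. So it is hit with probability at most CL²/Q + ε.

The probability in (9) is thus at most
$$C\lambda^{-1-\alpha}L\,(L^2\lambda^{\alpha+3}+\varepsilon)+C\varepsilon\le\lambda .\qquad∎$$

## 5. The small particles

Put $d_k=\min(1,\ell_k)^{\alpha/2}$.

**Proposition 9.** Let 1 < p ≤ 2 and pα ≥ 2. For every η > 0,
$$Z:=\mathbb E\sum_{k\le N}d_k^{\,p}\le C\varepsilon^{-3\eta}.$$

*Proof.* Fix λ ∈ [ε⁴,1], and put $d=\lambda^{\alpha/2}$ and $Q=\varepsilon^{-\eta}$. We bound G(λ) by counting hits on active components. Call a hit *short* if the component has current length at most d/Q, and *long* otherwise.

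**Step 1: reduction to long hits.** A particle hitting an active point has b ≥ d/C. By (4), a short hit multiplies $D_{j,n}$ on the component by at most $C/Q\le Q^{-1/2}$. Along any line of descent of components there are therefore at most 1 + 2(B+4)/η short hits.

Each hit leaves at most two components. So the number of hits is at most C times the sum of the number of long hits and the number of cells whose active set is ever hit. If the active set of a slit is hit, the slit breaks no later than that step. Lemma 7 now gives
$$G(\lambda)\le C\big(L^3/\lambda+\mathbb E\,\#\{\text{long hits}\}\big).\tag{10}$$

**Step 2: a long hit creates an exposed tip.** Let particle j < N make a long hit. Then $y_j\asymp\beta_j\ge d/C$, and Lemma 4(4) gives
$$w_j\ge C^{-1}\lambda\min(y_j,d/Q)\ge\lambda d/(CQ).$$
Call this slit *alive* at time n ≥ j if $\delta_{j,n}\ge1/2$ and none of the particles j+1, …, n landed within distance Qd of the then current coordinate of its tip.

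Choose a constant C₂ so that $d/C_2\le\min(\beta_j,d)/2$ for every such slit. While the slit is alive, the labels |x| < d/C₂ are not hit and stay within distance d/2 of the tip. By (3), at each step the value of −log γ′ at these points is at most four times its value at the tip. So $D_{j,n}\ge\delta_{j,n}^4\ge1/16$ on these labels. This has two consequences.

- The tips of alive slits are separated by at least d/C.
- By Lemma 5, each alive slit carries a set of length at least λd/(CQ) on which the level exceeds 1/C.

Let $A_n$ be the number of alive slits. Using G(1/C) ≤ C, we get
$$A_n\le C/d,\qquad \mathbb E\sum_{n<N}A_n\le\frac{CQ}{\lambda d}.\tag{11}$$

**Step 3: counting deaths.** At most C/d slits are alive at time N−1. An alive slit dies by a landing within distance Qd with conditional probability at most Qd per step. By (11), the expected number of such deaths is at most CQ²/λ.

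For any other death, the values of 1−γ′ at the tip, summed over the life of the slit, exceed 1/2. By (4) and the separation of the tips, the total contribution of particle k to all these sums is at most
$$\frac Cd\int_{Qd/2}^\infty\min\Big(1,\frac{d_k^2}{r^2}\Big)dr\le C\min\Big(\frac{d_k}d,\frac{d_k^2}{Qd^2}\Big)\le CQ^{1-p}\Big(\frac{d_k}d\Big)^p .$$
Hence
$$\mathbb E\,\#\{\text{long hits}\}\le C\big(d^{-1}+Q^2/\lambda+Q^{1-p}d^{-p}Z\big).$$

**Step 4: closing the estimate.** Since $d^p\le\lambda$ and $d^p\le d$, inequality (10) gives
$$\lambda^{p\alpha/2}G(\lambda)\le C(Q^2+Q^{1-p}Z).$$
Sum over the O(L) dyadic values λ ∈ [ε⁴,1]. Particles of level at most 2ε⁴ contribute O(1) to Z. Thus
$$Z\le CLQ^2+CLQ^{1-p}Z .$$
Now $Z\le n_*<\infty$ and $LQ^{1-p}\to0$, so Z ≤ CLQ². ∎

## 6. Proofs of Theorems 1 and 2

Let λ be as in Proposition 8. By (6) we may work with N in place of $N_T$.

**Proof of Theorem 1(a).** Put $\mathcal W=\mathbb E\sum_{n<N}W_n$. For μ ≥ λ, Proposition 8 gives
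$$G(\mu)\ge\frac{\mathcal W}{2\mu},\qquad\mathbb P\Big(\max_{k\le N}\ell_k>\mu\Big)\le\lambda+\frac{2\mathcal W}\mu .$$
If α < 1, then (5) gives $\mathcal W\le C\lambda^{1-\alpha}$, and we take $\mu=\lambda^{(1-\alpha)/2}$. If α = 1, then
$$\tfrac12\mathcal W\log(1/\lambda)\le\int_0^1G(\mu)\,d\mu=\mathbb E\sum_{k\le N}\min(\ell_k,1)\le C .$$
So $\mathcal W\le C/L$, and we take μ to be a large multiple of 1/L. In both cases $t_k\le\ell_k^\alpha$ finishes the proof. ∎

**Proof of Theorem 1(b).** For k ≤ N, let $\zeta_k=\ell_k$ if $\ell_k>\lambda$ and $\theta_k\notin E_{k-1}$, and let $\zeta_k=0$ otherwise. Choose p with max(1,2/α) < p < 2. Proposition 9, with η small, gives
$$\mathbb E\sum_{k\le N}t_k1_{\{\ell_k\le\lambda\}}\le\lambda^{\alpha(1-p/2)}Z\to0 .$$
Together with (9), this shows that
$$\max_{n\le N}\Big|T_n-\sum_{k\le n}\tau(\zeta_k^\alpha)\Big|\to0\quad\text{in probability}.\tag{12}$$

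For k > N, set $W_{k-1}=\lambda$ and take independent $\zeta_k$ with $\mathbb P(\zeta_k>\mu)=\lambda/\mu$ for μ ≥ λ. Enlarge the filtration accordingly. Let $V_k=W_0+\dots+W_{k-1}$, a predictable sequence tending to infinity. By (8), every $W_k$ is at most 2λ. For fixed v, μ > 0 it follows that
$$\sum_{k:V_k\le v}\mathbb P(\zeta_k>\mu\mid\mathcal F_{k-1})\to\frac v\mu,\qquad\max_k\mathbb P(\zeta_k>\mu\mid\mathcal F_{k-1})\to0 .$$
These are the hypotheses of the Poisson limit theorem for adapted arrays [DR, Theorem 3.1]. Its conclusion is that the points $(V_k,\zeta_k)$ converge in law to a Poisson process on [0,∞)×(0,∞] with intensity $dv\,\mu^{-2}d\mu$.

Since α > 1, (8) also gives
$$\mathbb E\sum_{V_k\le v}\tau(\zeta_k^\alpha)1_{\{\zeta_k\le\delta\}}\le Cv\,\delta^{\alpha-1}.$$
Hence $v\mapsto\sum_{V_k\le v}\tau(\zeta_k^\alpha)$ converges in the Skorokhod topology to the stated subordinator. A driftless subordinator with infinite Lévy measure almost surely jumps strictly over the fixed level T [Ber, §III.2]. So the ranges, intersected with [0,T], converge in law. By (12), the same holds for $\mathcal R_c$. ∎

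**Proof of Theorem 2.** Pass to a further subsequence along which $(\nu_c,\mathcal R_c)$ converges jointly, and realize the convergence almost surely. A compact interval in $[0,T]\setminus\mathcal R$ eventually contains no $T_n$. On it, $\nu_c$ is a fixed point mass times dt, and hence so is the limit. The set $\mathcal R$ is closed and has measure zero, which proves the first assertion.

Almost surely $T\notin\mathcal R$. So the limit Loewner chain $(\Psi_t)$ satisfies $\Psi_T=\Psi_a\circ f_{T-a}^\theta$ for some a < T and some θ. Its hull has a protruding analytic arc, so it is not a disk. The law of the hull is rotation invariant, and the only rotation invariant hulls are disks. Hence the hull is not deterministic.

Finally, (6) gives $\mathbb EN\le CL\,c^{-p/2}Z$. Apply Proposition 9 with p close to max(1,2/α), and use Markov's inequality. ∎

## 7. Proof of Theorem 3

Let q ≤ 1/8 and α ≤ q/4. In Steps 1–4, constants depend only on τ. In particular they do not depend on q, which is chosen last.

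Fix the current map Φ, and write
$$u=\log X,\qquad I=\langle X^q\rangle,\qquad s(\theta)=cX(\theta)^\alpha,\qquad t(\theta)=\tau(s(\theta)),\qquad m=P[s],$$
$$M(x)=\sup_yP[X^{2\alpha}](x,y)^{1/(2\alpha)},\qquad R(x)^2=cM(x)^\alpha .$$
Jensen's inequality and the L² maximal inequality for $X^{q/2}$ give
$$X(x,y)\le M(x),\quad cX^\alpha\le m\le R^2,\quad P[s^2]\le R^4,\quad\langle M^q\rangle\le CI,\quad\langle s\rangle\le c(1+I).\tag{13}$$

For a ∈ {1/2, 2}, put $q_a=q-a\alpha/2$ and
$$\mathcal E_a=\iint\omega_a|\nabla u|^2\,dx\,dy,\qquad\omega_a=c^{1-a/2}y^aX^{q_a}.$$
Near each of the finitely many singular points, X and |∇u| are O(1/distance). So I and $\mathcal E_a$ are finite. We will show that the change $\Delta\mathcal E$ in $\mathcal E=\mathcal E_{1/2}+\mathcal E_2$ caused by the next particle satisfies
$$\langle\Delta\mathcal E\rangle\le c\,(C'-I)\tag{14}$$
for a suitable q and a constant C′. Since $\mathcal E\ge0$ and $\mathcal E=0$ initially, this proves (1).

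### Step 1: one particle

Rotate so that θ = 0, and let $g=(f_t^0)^{-1}$. Put $\tilde y=\log|g|$, $v=\log|g'|$ and r = |z−1|. By conformal invariance of the Dirichlet integral,
$$\Delta\mathcal E_a=\iint F_a,\qquad F_a=\tilde\omega_a|\nabla u+\nabla v|^2-\omega_a|\nabla u|^2,\qquad\tilde\omega_a=\omega_a(\tilde y/y)^ae^{q_av}.$$

Loewner's equation $\partial_tg=-g(g+1)/(g-1)$ gives
$$\partial_t\log\tilde y=-\frac{e^{2\tilde y}-1}{\tilde y\,|g-1|^2},\qquad\partial_t\log g'=-1+\frac2{(g-1)^2},\qquad\partial_t(g-1)^2=-2g(g+1).$$
Integrating, we obtain the following, where t₀ is a small absolute constant and $k=\operatorname{Re}\,2/(z-1)^2$.

- **(A)** Always $\tilde y\le y$ and $e^v\tilde y\le y$. Hence $\tilde\omega_a\le\omega_a(\tilde y/y)^{1/4}$.
- **(B)** If y ≤ 2, then $|g-1|^2\le r^2+Ct$ and $1-\tilde y/y\ge C^{-1}\min(1,t/r^2)$.
- **(C)** If y ≤ 1 and t ≤ t₀r², then $|v|+|\log(\tilde y/y)|\le Ct/r^2$ and $\nabla v=t\nabla k+O(t^2/r^5)$.
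- **(D)** If y ≥ 1 and t ≤ 16t₀, then $|\nabla v|\le Cte^{-2y}$.

If $\tilde\omega_a\le(1-\delta)\omega_a$ with 0 < δ ≤ 1, Young's inequality gives
$$F_a\le-\tfrac\delta2\,\omega_a|\nabla u|^2+\tfrac3\delta\,\tilde\omega_a|\nabla v|^2.\tag{15}$$
Also, $f=f_t^0$ satisfies $zf'/f=(z-1)/\sqrt{(z-e^{i\beta})(z-e^{-i\beta})}$. Hence
$$|f''/f'|\le C\sum_{\zeta\in\{1,e^{\pm i\beta}\}}|z-\zeta|^{-1}\qquad(1<|z|\le e).\tag{16}$$

Let Ω = {y ≤ 1}. Call a point of Ω *far* from θ if t ≤ t₀r², and *near* otherwise. We claim that
$$\Delta\mathcal E_a\le Ct+CcM(\theta)^q-\frac1C\iint_{\rm near}\omega_a|\nabla u|^2+\iint_{\rm far}F_a .\tag{17}$$

Suppose first that t ≤ 16t₀. By (A), (D) and Lemma 4, the region y > 1 contributes at most Ct. At near points, use (15) with δ = 1/C. There Lemma 4(3) gives $yX\le C\sqrt t\,M(\theta)$, so by (A),
$$\tilde\omega_a\le Cc^{1-a/2}\,\tilde y^{\,a-q_a}\big(\sqrt t\,M(\theta)\big)^{q_a}.$$
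Change variables to g(z), which lies within C√t of 1 by (B). Since $a-q_a\ge1/4$, (16) gives
$$\iint_{\rm near}\tilde\omega_a|\nabla v|^2\le Cc^{1-a/2}t^{a/2}M(\theta)^{q_a}\le CcM(\theta)^q .$$

Suppose next that t > 16t₀. Then all of Ω is near. By Lemma 4 for the new map, the region $\tilde y>1$ contributes at most C. On $\{\tilde y\le1\}\supset\Omega$ we can take δ = 1/C in (15), by (B) if y ≤ 2 and trivially if y > 2. There $\tilde\omega_a\le C\tilde y^{1/4}$ by Lemma 4(1). So (16) bounds the integral of the last term of (15) by a constant, which is at most Ct. This proves (17).

Let A ≥ 1 be a constant to be chosen in Step 4, and put
$$\Omega'=\{(x,y)\in\Omega:X(x,y)^\alpha\ge M(x)^\alpha/A\}.$$

### Step 2: heights below R(x)

Take a = 1/2. At far points, (15) with δ = t/(Cr²) gives, for either value of a,
$$F_a\le-C^{-1}\omega_a|\nabla u|^2\,t/r^2+C\omega_a\,t/r^4.\tag{18}$$
By Lemma 4(3), $\omega_{1/2}\le Cc^{3/4}r^{1/2}M(\theta)^{q_{1/2}}$. So the last term of (18) integrates over the far points to at most $CcM(\theta)^q$. Averaging (17) over θ gives
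$$\langle\Delta\mathcal E_{1/2}\rangle\le Cc(1+I)-\frac1C\iint_\Omega\omega_{1/2}|\nabla u|^2\,\varkappa,\qquad\varkappa(x,y)=\langle\min(1,s/r^2)\rangle .$$
Here we used t ≥ min(s,1)/C and r < 4.

Let (x,y) ∈ Ω′ with y ≤ R = R(x), and put Y = min(1,R). For 0 ≤ σ ≤ 1,
$$\min(s,R^2)\ge\sigma s-\sigma^2s^2/(4R^2).$$
Take σ = m(x,Y)/R². By (13), $P[\min(s,R^2)](x,Y)\ge\frac34m(x,Y)^2/R^2$. By Lemma 4(3), $m(x,Y)\ge(y/Y)^\alpha R^2/(CA)$. Therefore
$$\varkappa\ge\frac{P[\min(s,Y^2)](x,Y)}{CY}\ge\frac{Y\,P[\min(s,R^2)](x,Y)}{CR^2}\ge\frac{Y(y/Y)^{2\alpha}}{CA^2}\ge\frac{\sqrt{Ry}}{C_A}.$$
The last inequality is clear if R ≤ 1. If R > 1, it follows from $R^2\le AX^\alpha\le CAy^{-\alpha}$.

Since $\sqrt R\ge c^{1/4}X^{\alpha/4}$, we conclude that
$$\langle\Delta\mathcal E_{1/2}\rangle\le Cc(1+I)-\frac c{C_A}\iint_{\Omega'\cap\{y\le R\}}yX^q|\nabla u|^2.\tag{19}$$

### Step 3: heights above R(x)

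Take a = 2, and write $\omega_2=y^2h$ with $h=X^{q-\alpha}$. We estimate $\langle1_{\rm far}F_2\rangle$ at each point of Ω. If y ≤ R, then (18) gives
$$\langle1_{\rm far}F_2\rangle\le Cy^2h\langle r^{-2}\rangle\le Chy .$$

If y > R, we keep the term linear in s. Put
$$\mathcal B=-C^{-1}\omega_2|\nabla u|^2s/r^2+2\omega_2\,s\,\nabla u\cdot\nabla k .$$
We use (A)–(C), together with |∇u| ≤ C/y, |∇k| ≤ C/r³ and $0\le s-t\le Cs^{3/2}$. For far θ they give
$$F_2\le\mathcal B+Ch\big(s^2/r^4+s^{3/2}/r^2\big)\le\mathcal B+Ch\big(s^2/r^4+s\big).$$
For near θ we have $|\mathcal B|\le Chs/r^2\le Chs^2/r^4$. Moreover,
$$\langle s/r^2\rangle\asymp m/y,\qquad\langle s^2/r^4\rangle\le CR^4/y^3,\qquad\langle sk\rangle=\langle s\rangle-m-\partial_ym .$$
The last identity comes from differentiating the Poisson kernel $\operatorname{Re}\frac{z+1}{z-1}$ in y. Young's inequality now yields
$$\langle1_{\rm far}F_2\rangle\le-\frac{yhm}C|\nabla u|^2+C\,\frac{y^3h}m\big(|\nabla^2m|^2+|\nabla m|^2\big)+Ch\Big(\frac{R^4}{y^3}+\langle s\rangle\Big).$$

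We integrate the error terms. First, $\iint_\Omega h\le C$ by Lemma 4(1), and
$$\int_0^1h\min(y,R^4/y^3)\,dy\le CM^{q-\alpha}R^2=CcM^q .$$
Second, h/m varies by a bounded factor on each disk of radius y/2 about (x,y), by Lemma 4(2) and Harnack's inequality. So the interior derivative estimate for the harmonic function m bounds the integral of the middle term by $C\iint y(h/m)|\nabla m|^2$.

Put p = q/α ≥ 4. By (13), $h\le(m/c)^{p-1}$. Green's formula then gives
$$\iint y\frac hm|\nabla m|^2\le c^{1-p}\iint y\,m^{p-2}|\nabla m|^2\le Cc^{1-p}\langle s^p\rangle=CcI .$$
Finally $hm\ge cX^q$. Averaging (17) gives
$$\langle\Delta\mathcal E_2\rangle\le Cc(1+I)-\frac cC\iint_{\Omega\cap\{y>R\}}yX^q|\nabla u|^2.\tag{20}$$

### Step 4: closing the estimate

The Hardy–Stein identity reads
$$I=X(\infty)^q+\frac{q^2}{2\pi}\iint yX^q|\nabla u|^2 .$$
The first term and the region y > 1 contribute at most C.

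On Ω∖Ω′ we have $X^{q/2}\le A^{-2}M^{q/2}$. Define
$$\Gamma(x)^2=q^2\int_0^1yX^{q/2}|\nabla u|^2\,dy .$$
Up to an absolute constant, Γ is bounded by the Littlewood–Paley g-function of $(\Phi')^{-q/4}$. The L⁴ bound for that function [Zyg, Ch. XIV] gives ⟨Γ⁴⟩ ≤ CI. By Cauchy–Schwarz and (13), the region Ω∖Ω′ contributes at most CA⁻²I. Fix A so that this is at most I/2. Then
$$I\le C+Cq^2\mathcal D,\qquad\mathcal D=\iint_{\Omega'}yX^q|\nabla u|^2 .$$

On the other hand, (19) and (20) give $\langle\Delta\mathcal E\rangle\le Cc(1+I)-c\mathcal D/C$. None of these constants depends on q. Choosing q small proves (14), and hence (1).

### Step 5: the limits

Constants may now depend on T. Write $s_n$ and $I_n$ for s and I at time n, and let $n_1=\lceil(T+1)e^T/c\rceil$. By (1),
$$\mathbb E\sum_{n<n_1}\langle s_n^{3/2}+s_n^2\rangle\to0 .$$
So $\max_{n\le n_1}t_n\to0$ in probability. For uniformly bounded $\mathcal F_n$-measurable functions $\varphi_n$ on 𝕋, a martingale variance bound also gives
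$$\sum_{n<n_1}\big(t_{n+1}\varphi_n(\theta_{n+1})-\langle s_n\varphi_n\rangle\big)\to0\quad\text{in probability}.\tag{21}$$

For n < $N_T$, Jensen's inequality gives $\langle s_n\rangle\ge ce^{-T}$. Thus (21) implies $\mathbb P(N_T\le n_1)\to1$. Also $\mathbb ET_n\le Ccn$ by (1). This proves both tightness statements.

Put
$$\chi_c=\sum_{n<N_T\wedge n_1}\frac{\langle(s_n-c)^2\rangle}{\langle s_n\rangle}.$$
We have $(X^\alpha-1)^2\le C\alpha(X^q+\log^-X)$. At time n we also have $\langle\log^-X\rangle=\langle\log^+X\rangle+T_n\le CI_n+T$. So (1) gives $\mathbb E\chi_c\le C\alpha$.

Let φ be continuous on 𝕋×[0,T]. Apply (21), stopped at $N_T$, to $\varphi(\cdot,T_n)$, to $\langle\varphi(\cdot,T_n)\rangle$ and to $\langle\varphi(\cdot,T_n)^2\rangle$. By Cauchy–Schwarz, with errors tending to zero in probability,
$$|\nu_c(\varphi)-\Lambda(\varphi)|=\Big|\sum_{n<N_T\wedge n_1}\big\langle(s_n-\langle s_n\rangle)\,\varphi(\cdot,T_n)\big\rangle\Big|+o(1)\le\sqrt{\chi_c\,\Lambda(\varphi^2)}+o(1).$$

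Pass to a joint subsequential limit (ν,χ). Then 𝔼χ ≤ Cα by Fatou's lemma. Almost surely, $|\nu(\varphi)-\Lambda(\varphi)|^2\le\chi\,\Lambda(\varphi^2)$ for all φ in a countable dense set. Hence ν = ρΛ with $\int(\rho-1)^2d\Lambda\le\chi$.

The last assertion of the theorem follows from continuity of the Loewner map, since Λ generates the disk of radius $e^T$. ∎
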